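\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zk}{\mathbb{Z}[\tfrac1k]}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\holim}{holim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{Construction}{Construction}[section]

\title[Rational Invariance of Diffeomorphism Groups]{Homology Cobordisms and Rational Invariance of Diffeomorphism Groups of Simply Connected Manifolds}
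\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\geq 6$. We prove that, up to finite groups, the homotopy type of the group of diffeomorphisms of a closed, simply connected $d$-manifold fixing a disk depends only on the rational homotopy type, the rational fundamental class, the rational Pontryagin classes, and whether the manifold is spin. There is no restriction on the degree, and for two given manifolds one finite set of primes accounts for the discrepancy in all degrees. The proof breaks a rational homology cobordism into surgeries along $\Z/k$-manifolds and studies each surgery by embedding calculus. As an application we identify the rational stable homology in Perlmutter's stability theorem for connected sums of highly connected rational homology spheres.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

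\subsection{Main result}
For a compact smooth manifold $M$ with non-empty boundary, write $\Diff^\partial(M)$ for the topological group of diffeomorphisms that are the identity near $\partial M$. For a closed manifold $M$, write $M'$ for the complement of an open disk. Perlmutter \cite{P} proved that the homology of $\BDiff^\partial(M\# W^{\# g})$ stabilizes with $g$ when $W$ is a suitable highly connected rational homology sphere of dimension $4n+1$. His theorem does not identify the limit. Behind this lies a more basic question: how much of the integral structure of a manifold is seen by its diffeomorphism group?

We show that, away from finitely many primes, almost none of it is. To say this precisely, call a finite group a \emph{$k$-group} if its order divides a power of the integer $k\geq1$.

\begin{defn}
A map of path-connected spaces is a \emph{$k$-isogeny} if its homotopy fibre has finitely many path components, each with finite fundamental group and with higher homotopy groups that are $k$-groups. Two path-connected spaces are \emph{$k$-isogenous} if some path-connected space admits a $k$-isogeny to each of them.
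\end{defn}

\begin{theorem}\label{thm:main}
Let $M_0$ and $M_1$ be closed, oriented, simply connected, smooth manifolds of dimension $d\geq6$ that satisfy the following conditions:
\begin{itemize}
\item there is a homotopy equivalence of rationalizations $(M_0)_\Q\simeq(M_1)_\Q$ under which the fundamental classes and the rational Pontryagin classes correspond;
\item either both manifolds are spin or neither is.
\end{itemize}
Then $\BDiff^\partial(M_0')$ and $\BDiff^\partial(M_1')$ are $k$-isogenous for some $k$. Moreover, $k$ can be chosen so that:
\begin{enumerate}
\item[(i)] $\pi_i\Diff^\partial(M_0')\otimes\Zk\cong\pi_i\Diff^\partial(M_1')\otimes\Zk$ for all $i\geq1$;
\item[(ii)] the classifying spaces of the identity components of the two groups are rationally equivalent;
\item[(iii)] some finite covers of $\BDiff^\partial(M_0')$ and $\BDiff^\partial(M_1')$ have isomorphic rational cohomology rings.
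\end{enumerate}
\end{theorem}

The two manifolds may have different torsion, and the equivalence need not respect the integral lattices in homology. For example, the theorem applies to $S^2\times S^5$ and any Aloff--Wallach space $SU(3)/S^1$, and to $S^d$ and any simply connected spin rational homology sphere. If no disk is fixed, we obtain the following.

\begin{corollary}\label{cor:closed}
For $M_0$ and $M_1$ as above, $\pi_i\Diff(M_0)\otimes\Q\cong\pi_i\Diff(M_1)\otimes\Q$ for all but finitely many $i$.
\end{corollary}

\begin{remark}
Sullivan \cite{Su} described the mapping class group of a closed simply connected manifold, up to finite ambiguity, in terms of its rational homotopy type and Pontryagin classes. There are such descriptions of the higher homotopy groups for block diffeomorphisms \cite{BM}, and for diffeomorphisms in the concordance stable range \cite{Bu}. Beyond that range, calculations have been made for particular manifolds, see for instance \cite{KRW, LM}. The closest result in all degrees known to us is that of Dwyer and Szczarba \cite{DS}, who showed that connected sum with a homotopy sphere does not change the identity component of the diffeomorphism group away from finitely many primes; see also \cite{Kr}. Theorem \ref{thm:main} may also be compared with the real homotopy invariance of configuration spaces \cite{CW, Id}, which we do not use.
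\end{remark}

\subsection{Homology cobordisms}
Let $M_0$ and $M_1$ be compact manifolds with the same boundary. A \emph{$\Zk$-homology cobordism} between them is a cobordism $W$ that is a product over the boundary and has $H_*(W,M_i;\Zk)=0$ for $i=0,1$. We deduce Theorem \ref{thm:main} from the next result, which also specifies the primes involved.

\begin{theorem}\label{thm:cob}
Let $M_0$ and $M_1$ be compact, simply connected manifolds of dimension $d\geq6$ with the same non-empty boundary, and let $W$ be a simply connected $\Zk$-homology cobordism between them. Suppose that $W$ is spin, or that neither $M_0$ nor $M_1$ is spin. Then $\BDiff^\partial(M_0)$ and $\BDiff^\partial(M_1)$ are $k$-isogenous.
\end{theorem}

The spin condition holds automatically when $k$ is odd.

\subsection{The stabilization map}
For a closed $d$-manifold $\Sigma$, extension by the identity defines a map
\[
s:\BDiff^\partial(M)\longrightarrow\BDiff^\partial(M\#\Sigma).
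\]
The manifolds $W_k$ of \cite{P} are $(2n-1)$-connected and $(4n+1)$-dimensional, with $n\geq2$ and $H_{2n}(W_k;\Z)=(\Z/k)^2$. The following theorem applies to $\Sigma=W_k^{\# g}$ for every $g$.

\begin{theorem}\label{thm:stab}
Let $M$ be a compact, simply connected manifold of dimension $d\geq 6$ with non-empty boundary, and let $\Sigma$ be a closed, $2$-connected $\Zk$-homology $d$-sphere. Then $s$ is an isomorphism on $\pi_i(-)\otimes\Zk$ for $i\geq2$, and it is surjective on rational homology. If $M=D^d$, then $s$ is an isomorphism on rational homology.
\end{theorem}

\begin{corollary}\label{cor:stable}
For all $g$ we have
\[
H^*(\BDiff^\partial((W_k^{\# g})');\Q)\cong H^*(\BDiff^\partial(D^{4n+1});\Q),
\]
and all rational Miller--Morita--Mumford classes of positive degree vanish in this ring.
\end{corollary}

The stable cohomology therefore contains the classes of Farrell--Hsiang \cite{FaH} and Watanabe \cite{Wat}, and computing it is the same problem as computing the cohomology for the disk. This contrasts with stabilization by $S^n\times S^n$, where Miller--Morita--Mumford classes generate the stable rational cohomology \cite{GRW}.

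\begin{remark}
We do not determine the $k$-primary part of the stable homology. We also do not know how to remove the finitely many exceptional degrees in Corollary \ref{cor:closed}, or the spin condition in Theorem \ref{thm:main}.
\end{remark}

\subsection{Methodology}
A $\Zk$-homology cobordism does not provide a map between the diffeomorphism groups of its ends. We cut it into pieces that have handles in two adjacent indices. The attaching region of such a piece is a thickened $\Z/k$-manifold, or a matrix version of one. After adding arcs and $2$-disks, as in the construction of the Moore spaces in \cite{P}, it becomes $\Zk$-acyclic. Its complement $N$ lies in both ends of the piece, which gives a map from $\Diff^\partial(N)$ to each of the two diffeomorphism groups.

The fibres of the resulting maps of classifying spaces are spaces of embeddings of $\Zk$-acyclic manifolds. In handle codimension at least $3$ we show by embedding calculus that their homotopy groups are $k$-groups. This use of embedding calculus follows Weiss \cite{We21} and Kupers \cite{Ku}. Codimension $2$ cannot be avoided when the second homology lattices differ, and there the convergence theorem does not apply. We treat this case by comparing several convergent towers. The device of cancelling $2$-handles by $3$-handles comes from Krannich and Kupers \cite{KK}; see also \cite{BKK} for the reduction to a neighborhood of a $2$-skeleton. The cobordism needed for Theorem \ref{thm:main} is produced by rational surgery in the manner of \cite{BLLV, Su}.

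\subsection{Organization}
Section \ref{sec:finite} collects facts about spaces with finite homotopy groups, and Section \ref{sec:emb} applies them to spaces of embeddings. Section \ref{sec:balls} contains the main technical result, Theorem \ref{thm:ball}. We prove Theorem \ref{thm:cob} in Section \ref{sec:cob}, and Theorem \ref{thm:main} and its corollary in Section \ref{sec:surgery}. Section \ref{sec:stab} treats the stabilization map.

\section{Finiteness Techniques}\label{sec:finite}

\begin{defn}
A space is \emph{$k$-finite} if it has finitely many path components (possibly none) and all of its homotopy groups, at all base points, are $k$-groups.
\end{defn}

\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item[(i)] If the base and all the fibres of a fibration are $k$-finite, so is the total space.
\item[(ii)] A finite homotopy limit of $k$-finite spaces is $k$-finite.
\item[(iii)] Let $(Y,Y_0)$ be a finite CW pair, and let $E\to Y$ be a fibration with a section over $Y_0$. The space of extensions of this section over $Y$ is $k$-finite in each of the following cases:
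\begin{enumerate}
\item[(a)] the fibres are $k$-finite;
\item[(b)] the fibres $F$ are connected and simple, and the cohomology groups $H^*(Y,Y_0;\pi_jF)$, taken with local coefficients, are $k$-groups for all $j$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the long exact sequence. The homotopy pull-back of $X\to Z\leftarrow X'$ fibres over $X\times X'$, and each fibre is empty or a loop space of $Z$. This gives (ii). In case (a), attaching a $j$-cell to $Y$ changes the section space by a fibration whose fibres are empty or $j$-fold loop spaces of a fibre of $E$. In case (b) we use the Moore--Postnikov tower of $E\to Y$. The space of lifts through its $j$-th stage is empty or has homotopy groups $H^{j-i}(Y,Y_0;\pi_jF)$, and only finitely many stages affect a given degree.
\end{proof}

\begin{lemma}\label{lem:isogeny}
Being $k$-isogenous is an equivalence relation. A $k$-isogeny $f$ induces a rational equivalence of universal covers, and it factors as a rational homology isomorphism followed by a finite covering map. If its fibre is $k$-finite, then $f$ is an isomorphism on $\pi_i(-)\otimes\Zk$ for $i\geq2$.
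\end{lemma}

\begin{proof}
A composite of $k$-isogenies is a $k$-isogeny. So is the restriction of a base change of a $k$-isogeny to a path component. This proves transitivity. The statements about homotopy groups follow from the long exact sequence. The image of $\pi_1(f)$ has finite index, so $f$ lifts to the corresponding finite cover. The fibre of the lift is connected with finite homotopy groups, and hence is rationally acyclic.
\end{proof}

\section{Spaces of Embeddings}\label{sec:emb}

From now on $d\geq6$, and submanifolds are compact and of codimension zero unless stated otherwise. Corners are smoothed where necessary, and $B\setminus A$ denotes the closure of the complement of $A$ in $B$. We abbreviate $\M(B)=\BDiff^\partial(B)$. A map is a \emph{$\Zk$-equivalence} if it is an isomorphism on $\Zk$-homology.

\subsection{Embedding calculus}
Let $Y\subset M$ be a submanifold and put $Y_0=Y\cap\partial M$. Let $\Emb(Y,M)$ be the space of embeddings that agree with the inclusion near $Y_0$ and send $Y\setminus Y_0$ to the interior. The \emph{handle dimension} of $Y$ is the least $h$ such that $Y$ is built from a collar on $Y_0$ by attaching handles of index at most $h$.

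Write $\Conf_S(M)$ for the space of injections of a finite set $S$ into the interior of $M$, and $\Conf_r(M)$ when $S=\{1,\dots,r\}$. Put
\[
D_r(M)=\holim_{S\subsetneq\{1,\dots,r\}}\Conf_S(M).
\]
Let $\Delta\subset Y^r$ be the set of tuples that have two equal coordinates or a coordinate in $Y_0$. The following theorem is contained in \cite[Sections 9 and 10]{We99}, \cite[Corollary 2.5]{GW} and \cite{GK}; see also \cite[Section 3]{Ku}.

\begin{theorem}[Goodwillie, Klein, Weiss]\label{thm:cal}
There is a tower $\Emb(Y,M)\to\cdots\to T_2(Y,M)\to T_1(Y,M)$, natural for inclusions of sources and of targets, with the following properties.
\begin{enumerate}
\item[(i)] $T_1(Y,M)$ is equivalent to the space of fibrewise linear isomorphisms $TY\to TM$ that are standard near $Y_0$.
\item[(ii)] For $r\geq2$, a point of $T_{r-1}(Y,M)$ determines an equivariant map $\Conf_r(Y)\to D_r(M)$, where equivariance refers to the symmetric group. The homotopy fibre of $T_r\to T_{r-1}$ over this point is the space of equivariant homotopy lifts to $\Conf_r(M)$ that agree with a prescribed lift near $\Delta$.
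\item[(iii)] If $Y$ has handle dimension $h\leq d-3$, then $\Emb(Y,M)\to T_r(Y,M)$ is $(r(d-h-2)+1-h)$-connected.
\end{enumerate}
\end{theorem}

Suppose that $M$ is simply connected. The spaces $\Conf_S(M)$ are then simply connected and of finite type. By the Blakers--Massey theorem, $\Conf_r(M)\to D_r(M)$ is $((r-1)(d-2)+1)$-connected for $r\geq2$. Hence $D_r(M)$ and the fibre of this map are simply connected, with finitely generated homotopy groups.

\begin{lemma}\label{lem:source}
Let $M$ be simply connected, and let $Y'\subset Y\subset M$ be submanifolds of handle dimension at most $d-3$ with $Y'\cap\partial M=Y_0$. If $Y'\to Y$ is a $\Zk$-equivalence, then all homotopy fibres of $\Emb(Y,M)\to\Emb(Y',M)$ are $k$-finite.
\end{lemma}

\begin{proof}
Fix a point of $\Emb(Y',M)$, and let $E_r$ be the homotopy fibre of $T_r(Y,M)\to T_r(Y',M)$ over its image. By Theorem \ref{thm:cal}(iii) it suffices to prove that every $E_r$ is $k$-finite.

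A point of $E_1$ is an extension from $Y'$ to $Y$ of a map to $M$, together with an extension of a bundle isomorphism. These are section problems with fibres $M$ and $SO(d)$. The coefficient systems are trivial because $M$ and $Y$ are orientable. So Lemma \ref{lem:finite} shows that $E_1$ is $k$-finite.

For $r\geq2$, a fibre of $E_r\to E_{r-1}$ is a space of sections over the unordered configuration space of $Y$, prescribed near $\Delta$ and on the configurations that lie in $Y'$. Over the ordered configuration space the coefficient systems are trivial, since they are pulled back from $D_r(M)$. The space $Y^r/\Delta$ is the total cofibre of a finite diagram of smash powers $(Y/Y_0)^{\wedge j}$ and diagonal maps. This description is natural for $Y'\subset Y$, so by the K\"unneth theorem
\[
H^*(Y^r,(Y')^r\cup\Delta;\Zk)=0.
\]
The cohomology groups of this pair with finitely generated constant coefficients are therefore $k$-groups. The symmetric group acts freely away from $\Delta$. By the Cartan--Leray spectral sequence, the cohomology groups of the unordered pair with the relevant local coefficients are also $k$-groups. The claim now follows by induction from Lemma \ref{lem:finite}.
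\end{proof}

\begin{lemma}\label{lem:target}
Let $N\subset M$ be a $\Zk$-equivalence of simply connected manifolds. Let $Y\subset N$ have handle dimension at most $d-3$, and suppose that $Y\cap\partial N=Y\cap\partial M$. Then all homotopy fibres of $\Emb(Y,N)\to\Emb(Y,M)$ are $k$-finite.
\end{lemma}

\begin{proof}
The inclusion $N\to M$ remains a $\Zk$-equivalence after the same finite set is deleted from both sides. By induction over the fibrations that forget a point, $\Conf_S(N)\to\Conf_S(M)$ is a $\Zk$-equivalence of simply connected spaces of finite type. Its fibre is thus $k$-finite, by Serre's theorem. By Lemma \ref{lem:finite}(ii), the fibres of
\[
\Conf_r(N)\longrightarrow\Conf_r(M)\times^h_{D_r(M)}D_r(N)
\]
are $k$-finite as well. The fibres of $\Fr(N)\to\Fr(M)$, where $\Fr$ denotes the frame bundle, are those of $N\to M$. Lemma \ref{lem:finite}, parts (i) and (iii)(a), now shows inductively that $T_r(Y,N)\to T_r(Y,M)$ has $k$-finite fibres for all $r$. We conclude by Theorem \ref{thm:cal}(iii).
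\end{proof}

\subsection{Admissible inclusions}
For an inclusion $A\subset B$, let $\Phi(A,B)$ denote the homotopy fibre of $\M(A)\to\M(B)$. It is the homogeneous space $\Diff^\partial(B)/\Diff^\partial(A)$, so its path components are all equivalent. By the isotopy extension theorem it is a union of path components of $\Emb(B\setminus A,B)$. For $A\subset B\subset C$ there is a fibre sequence
\begin{equation}\label{eq:triple}
\Phi(A,B)\longrightarrow\Phi(A,C)\longrightarrow\Phi(B,C),
\end{equation}
in which the second map restricts embeddings.

\begin{defn}
An inclusion $A\subset B$ is \emph{admissible} if $B\setminus A$ has handle dimension at most $d-3$. Equivalently, $B$ is obtained from $A$ by attaching a collar and handles of index at least $3$.
\end{defn}

\begin{proposition}\label{prop:adm}
Let $A\subset B$ be a $\Zk$-equivalence of simply connected manifolds. Then $\Phi(A,B)$ is $k$-finite in each of the following cases:
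\begin{enumerate}
\item[(i)] $A\subset B$ is admissible;
\item[(ii)] $B$ lies in the interior of a manifold $C$ such that $A\subset C$ and $B\subset C$ are admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), apply Lemma \ref{lem:source} with $Y=B\setminus A$ and $Y'$ a collar on $Y\cap\partial B$, noting that $\Emb(Y',B)$ is contractible. For (ii), apply it with $Y=C\setminus A$ and $Y'=C\setminus B$, and use (\ref{eq:triple}). In both cases excision and Lefschetz duality give $H_*(Y,Y';\Zk)\cong H^{d-*}(B,A;\Zk)=0$.
\end{proof}

In case (ii) the manifold $B\setminus A$ may have handle dimension $d-2$, so its own tower need not converge.

\section{Removing a Homology Ball}\label{sec:balls}

\begin{defn}
Let $M$ be simply connected. A \emph{$k$-ball} in $M$ is a submanifold $K$ such that $\widetilde H_*(K;\Zk)=0$, the intersection $\delta=K\cap\partial M$ is a $(d-1)$-disk, and $N=M\setminus K$ is simply connected.
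\end{defn}

Neither $K$ nor its boundary is required to be simply connected. Put $P=K\cap N$. By duality $P$ is connected, and
\begin{equation}\label{eq:dual}
H_*(M,N;\Zk)\cong H_*(K,P;\Zk)\cong H^{d-*}(K,\delta;\Zk)=0.
\end{equation}
We say that two simply connected manifolds have the same \emph{parity} if both are spin or neither is. A $2$-connected inclusion preserves parity.

\begin{theorem}\label{thm:ball}
Let $K$ be a $k$-ball in $M$, and suppose that $N=M\setminus K$ has the same parity as $M$. Then $\M(N)\to\M(M)$ is a $k$-isogeny.
\end{theorem}

The theorem follows from Propositions \ref{prop:higher} and \ref{prop:index} below. We will use two standard facts about a compact connected cobordism $V$ of dimension $m$, with connected incoming boundary $\partial_-V$.
\begin{enumerate}
\item[(H1)] If $(V,\partial_-V)$ is $r$-connected and $r\leq m-4$, then $V$ has a handle decomposition relative to $\partial_-V$ with no handles of index at most $r$ \cite{Wa71}.
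\item[(H2)] Suppose that there are no handles of index $0$ or $1$, and let $2\leq q\leq m-2$. Then any basis of the group of handle $q$-chains can be realized by sliding $q$-handles \cite[Theorem 7.6]{Mi}.
\end{enumerate}
The $q$-cycles form a direct summand of the $q$-chains. So by (H2) we may arrange that some of the $q$-handles form a basis of the cycles. We call these the \emph{cycle handles}, and the other $q$-handles the \emph{relation handles}. The boundary operator is injective on the span of the relation handles.

\subsection{Homology concentrated in degree two}

\begin{lemma}\label{lem:two}
Let $A\subset B$ be a $\Zk$-equivalence of simply connected manifolds of the same parity, with non-empty boundaries. Suppose that $H_j(A;\Zk)=0$ for $j\geq3$. Then $\pi_1\Phi(A,B)$ is finite, and $\pi_i\Phi(A,B)$ is a $k$-group for $i\geq2$.
\end{lemma}

\begin{proof}
By (H1), $A$ has a handle decomposition with one $0$-handle and no $1$-handles. Let $A_2\subset\operatorname{Int}A$ be the union of the $0$-handle, the $2$-handles and the relation $3$-handles. Then $A_2\subset A$ is admissible. It is a $\Zk$-equivalence, because $H_j(A,A_2)$ is zero for $j\leq2$ and is isomorphic to $H_j(A)$ for $j\geq3$. Since $3\leq d-3$, the boundary $\partial A_2$ is connected and simply connected.

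By van Kampen's theorem $B\setminus A_2$ is simply connected. So $B$ is built from $A_2$ by attaching handles of index at least $2$. Let $B_2\subset \operatorname{Int}B$ be the union of $A_2$, the $2$-handles and the relation $3$-handles. Then $B_2\subset B$ is admissible. The only homology group of $(B_2,A_2)$ is $H_2(B,A_2)$, which is a $k$-group. Hence $A_2\subset B_2$ and $B_2\subset B$ are $\Zk$-equivalences. All four manifolds have the same parity.

The map $\pi_2(B_2)\to H_2(B_2,A_2)$ is onto. Choose finitely many classes in $\pi_2(B_2)$ whose images generate. We may assume that $w_2$ vanishes on them. Indeed, if $B_2$ is not spin then neither is $A_2$, and we may correct each class by an element of $\pi_2(A_2)$. The manifold $B_2$ has handles of index at most $3\leq d-3$, so $\partial B_2\to B_2$ is $2$-connected. Our classes are therefore represented by disjoint embedded $2$-spheres in $\partial B_2$ with trivial normal bundles. Attach a collar and $3$-handles along these spheres, and call the result $C$.

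The inclusion $B_2\subset C$ is admissible by construction. The cobordism $C\setminus A_2$ and its incoming boundary $\partial A_2$ are simply connected, and $H_2(C,A_2)=0$. So $A_2\subset C$ is admissible by (H1).

Proposition \ref{prop:adm} shows that $\Phi(A_2,A)$, $\Phi(B_2,B)$ and $\Phi(A_2,B_2)$ are $k$-finite. By (\ref{eq:triple}), so is $\Phi(A_2,B)$. The lemma now follows from the fibre sequence $\Phi(A_2,A)\to\Phi(A_2,B)\to\Phi(A,B)$.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{prop:higher}
Under the hypotheses of Theorem \ref{thm:ball}, $\pi_1\Phi(N,M)$ is finite and $\pi_i\Phi(N,M)$ is a $k$-group for $i\geq2$.
\end{proposition}

\begin{proof}
Choose circles in $P$ that generate $\pi_1(P)$. They bound disjoint embedded disks in $N$, since $N$ is simply connected and $d\geq5$. Choose further disjoint disks in $N$, bounding trivial circles in $P$, that represent generators of $\pi_2(N)$. Let $A\subset N$ be the union of a collar on $P$ and the $2$-handles with these disks as cores. Put
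\[
B=K\cup A,\qquad Y=M\setminus B=N\setminus A,\qquad P'=Y\cap A.
\]

The manifolds $A$ and $P'$ are simply connected. By van Kampen's theorem $Y$ is simply connected and $\pi_1(B)\cong\pi_1(M)=1$. Since $\pi_2(A)\to\pi_2(N)$ is onto, we have $H_2(Y,P')=H_2(N,A)=0$. By (H1), both $A\subset N$ and $B\subset M$ are admissible. In particular $A$ and $B$ have the same parity.

The inclusion $A\subset B$ is a $\Zk$-equivalence by (\ref{eq:dual}). The manifold $B$ is obtained from $K$ by attaching $2$-handles, so its $\Zk$-homology vanishes above degree $2$. Thus Lemma \ref{lem:two} applies to $A\subset B$.

Now consider the square formed by $\M(A)$, $\M(B)$, $\M(N)$ and $\M(M)$, and let $T$ be its total homotopy fibre. There are fibre sequences
\[
T\to\Phi(A,N)\to\Phi(B,M)\qquad\text{and}\qquad T\to\Phi(A,B)\to\Phi(N,M).
\]
The map $\Phi(A,N)\to\Phi(B,M)$ is the restriction of $\Emb(Y,N)\to\Emb(Y,M)$ to some path components. So $T$ is $k$-finite by Lemma \ref{lem:target}. The second fibre sequence gives the result.
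\end{proof}

\subsection{Path components}
It remains to control $\pi_0$. This is a relative version of Sullivan's finiteness arguments \cite{Su}.

\begin{proposition}\label{prop:index}
If $K$ is a $k$-ball in $M$, then the image of $\pi_0\Diff^\partial(N)$ in $\pi_0\Diff^\partial(M)$ has finite index.
\end{proposition}

\begin{proof}
Let $G(M)$ be the group of homotopy classes of self-equivalences of $M$ relative to $\partial M$. We first show that the image of $G(N)\to G(M)$ has finite index.

By Lemma \ref{lem:finite}(iii), there are finitely many homotopy classes of maps $K\to M$ relative to $\delta$. So a subgroup of finite index in $G(M)$ comes from the group $G_K$ of classes of self-equivalences relative to $K\cup\partial M$. Let $\iota:N\to M$ be the inclusion. The group $G_K$ acts on the homotopy classes of maps $N\to M$ relative to $\partial N$, taken modulo precomposition with $G(N)$. If $\varphi\in G_K$ fixes the class of $\iota$, then $\varphi\iota\simeq\iota\psi$ for some $\psi\in G(N)$, and so $\varphi\simeq\mathrm{id}_K\cup\psi$. It therefore suffices to show that the orbit of $\iota$ is finite.

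The fibre $F$ of $\iota$ is connected and has finite homotopy groups. The Moore--Postnikov tower of each $\varphi\iota$ consists of principal fibrations between spaces of finite type. Given the stage $N_{j-1}$, the stage $N_j$ together with its map from $\partial N$ is classified by an element of the finite group $H^{j+1}(N_{j-1},\partial N;\pi_jF)$. So only finitely many $(d+1)$-st stages occur, up to equivalence over $M$ and under $\partial N$. Since $\dim N=d$, an equivalence between two such stages lifts to a self-equivalence of $N$ relative to $\partial N$. Hence the orbit is finite.

Next we pass to diffeomorphisms. By Cerf's theorem \cite{Ce}, pseudoisotopy implies isotopy for $N$ and $M$. There is thus an exact sequence
\[
\mathcal S_\partial(M\times I)\to\pi_0\Diff^\partial(M)\to G(M)\to\mathcal S_\partial(M),
\]
where $\mathcal S_\partial$ is the smooth structure set and the last map is the action on the base point. The corresponding sequence for $N$ maps to this one by extension by the identity.

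Compare the surgery exact sequences \cite[Chapter 10]{Wa} of $N$ and $M$. The $L$-groups agree. The collapse map $M/\partial M\to N/\partial N$ is a rational homology equivalence, so the maps on normal invariants have finite kernel and cokernel. Also $L_{d+1}(\Z)$ acts on the structure sets through the finite group $bP_{d+1}$. It follows that
\begin{enumerate}
\item[(a)] the preimage of the base point under $\mathcal S_\partial(N)\to\mathcal S_\partial(M)$ is finite;
\item[(b)] the image of $\mathcal S_\partial(N\times I)\to\mathcal S_\partial(M\times I)$ has finite index.
\end{enumerate}
Consider the group of pairs $(\varphi,\psi)\in\pi_0\Diff^\partial(M)\times G(N)$ with $\varphi\simeq\mathrm{id}_K\cup\psi$. By the first part of the proof, it projects onto a subgroup of finite index in $\pi_0\Diff^\partial(M)$. By (a), on a further subgroup of finite index $\psi$ is represented by a diffeomorphism. For such a pair, $\varphi$ is the product of an element from $\mathcal S_\partial(M\times I)$ and an element from $\pi_0\Diff^\partial(N)$. Now (b) completes the proof.
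\end{proof}

\section{$\Z/k$-Manifolds and Homology Cobordisms}\label{sec:cob}

In this section $W$ is the cobordism of Theorem \ref{thm:cob}.

\subsection{Decomposition into blocks}
The manifolds $W$, $M_0$ and $M_1$ are simply connected and $\dim W\geq7$. So $W$ has a handle decomposition relative to $M_0$ in which all indices lie between $2$ and $d-1$ \cite[Section 8]{Mi}. Using (H2), divide the handles of each index into relation handles and cycle handles, and attach the relation handles first.

The handle chain complex is $\Zk$-acyclic. Hence all $2$-handles are cycle handles and all $(d-1)$-handles are relation handles. This expresses $W$ as a composite of \emph{blocks} $V_q$, for $2\leq q\leq d-2$, where $V_q$ consists of the cycle $q$-handles and the relation $(q+1)$-handles. The incidence matrix of a block is square and is invertible over $\Zk$.

Let $L$ be a level between two blocks, and let $W_L$ be the part of $W$ below it. Then $W_L$ is simply connected. It is obtained from $L$ by attaching dual handles of index at least $3$, so $L\to W_L$ is $2$-connected. Thus $L$ is simply connected. It is spin if $W$ is spin, and it is not spin if $M_0$ is not. So all the levels, including $M_0$ and $M_1$, have the same parity.

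\subsection{The common submanifold}
Let $V$ be a non-empty block, with ends $L_-$ and $L_+$ and with handles of indices $q$ and $q+1$. Turning $V$ upside down replaces $q$ by $d-q$. We may therefore assume that $2\leq q\leq d/2\leq d-3$.

\begin{Construction}\label{con:ball}
Make the attaching spheres of the $(q+1)$-handles transverse to the belt spheres of the $q$-handles. The part of each attaching sphere outside a neighborhood of the belt spheres is a $q$-sphere with at least one disk removed, and it lies in $L_-$. Let $K_1\subset\operatorname{Int}L_-$ be the union of the attaching regions $S^{q-1}\times D^{d-q+1}$ of the $q$-handles and the thickenings of these punctured spheres. The complement $L_-\setminus K_1$ is not affected by any of the surgeries, so it is also a submanifold of $L_+$.

The manifold $K_1$ is built from handles of index at most $q$. It deformation retracts onto a complex $Q$ obtained by gluing the punctured spheres to a disjoint union $S$ of $(q-1)$-spheres. (For one pair of handles meeting in $k$ points of the same sign, $Q$ is the image of the $\Z/k$-manifold $V^q_k$ of \cite{P}.) The group $H_q(Q,S)$ is free on the punctured spheres, and the only other non-zero relative homology group is in degree $1$. The boundary map $H_q(Q,S)\to H_{q-1}(S)$ is, up to signs, the incidence matrix of the block. Therefore $H_j(K_1;\Zk)=0$ for $j\geq2$, and the torsion subgroup of $H_1(K_1;\Z)$ is a $k$-group.

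Add thickened arcs, in the pattern of a tree, that join the components of $K_1$ to each other and to a disk $\delta\subset\partial L_-$. Then choose a basis of $H_1(K_1;\Z)$ modulo torsion. Since $q\leq d-3$, the basis is represented by circles in the frontier of the submanifold constructed so far, and the complement of that submanifold is simply connected. So the circles bound disjoint embedded disks in the complement. Add the $2$-handles with these cores, and call the result $K_-\subset L_-$.
\end{Construction}

\begin{proposition}\label{prop:common}
The manifold $N=L_-\setminus K_-$ is the complement of a $k$-ball in $L_-$ and of a $k$-ball in $L_+$. It has the same parity as $L_-$ and $L_+$.
\end{proposition}

\begin{proof}
By construction $K_-$ is $\Zk$-acyclic and has handle dimension at most $d-3$. So $N\subset L_-$ is $2$-connected. It follows that $N$ is simply connected and has the parity of $L_-$, and that $K_-$ is a $k$-ball.

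The two inclusions $N\to L_\pm\to V$ are homotopic. Both maps $L_\pm\to V$ are $\Zk$-equivalences, and so is $N\to L_-$. Hence $N\to L_+$ is a $\Zk$-equivalence. The submanifold $K_+=L_+\setminus N$ meets the boundary in $\delta$, and $H^*(K_+,\delta;\Zk)\cong H_{d-*}(L_+,N;\Zk)=0$. So $K_+$ is a $k$-ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob}]
By Proposition \ref{prop:common} and Theorem \ref{thm:ball}, each block gives $k$-isogenies $\M(L_-)\leftarrow\M(N)\to\M(L_+)$. Now apply Lemma \ref{lem:isogeny}.
\end{proof}

\section{Rational Surgery}\label{sec:surgery}

\begin{proposition}\label{prop:surgery}
Let $M_0$ and $M_1$ be as in Theorem \ref{thm:main}. There are a closed, simply connected rational homology $d$-sphere $\Sigma$ and a simply connected rational homology cobordism $W$ from $M_0\#\Sigma$ to $M_1$. If the $M_i$ are spin, then $\Sigma$ and $W$ can be chosen to be spin.
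\end{proposition}

\begin{proof}
Let $X$ be the common rationalization of the $M_i$. Let $H$ be $Spin$ if the $M_i$ are spin and $SO$ otherwise, so that $BH_\Q\simeq\prod_{j\geq1}K(\Q,4j)$. The Pontryagin classes of the stable normal bundles define a map $X\to BH_\Q$. Put
\[
E=X\times^h_{BH_\Q}BH,
\]
with the stable vector bundle pulled back from $BH$. The fibre $F$ of $E\to X$ is simply connected and rationally acyclic. By hypothesis both $M_i$ have normal $E$-structures for which $M_i\to E$ is a rational equivalence.

\smallskip
\emph{Step 1: a bordism.} The groups $H_*(X,\mathrm{pt};\Z)$ are rational vector spaces. By the Serre spectral sequence so are the groups $H_*(E,F;\Z)$, and hence so are the relative normal bordism groups $\Omega_*(E,F)$. Therefore $\Omega_d(E,F)\cong H_d(X;\Q)$. The fundamental classes of the $M_i$ agree in this group. So there is a closed connected $F$-manifold $\Sigma_0$ such that $M_0\#\Sigma_0$ is $E$-bordant to $M_1$.

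\smallskip
\emph{Step 2: surgery away from the middle dimension.} We will apply the following argument twice: to $V=\Sigma_0$ over $Z=F$, and to an $E$-bordism $V$ whose two ends are rationally equivalent to $Z=E$. Let $m=\dim V$, and let $K_j$ be the kernel of the surjection $H_j(V;\Q)\to H_j(Z;\Q)$. For $0<j<m$ the intersection pairing between $K_j$ and $K_{m-j}$ is non-degenerate. In the second case this is Lefschetz duality, because $K_*$ is isomorphic to the homology of $V$ relative to either end.

First make $V$ simply connected by surgery. Suppose that $K_i=0$ for $i<j$. By the rational Hurewicz theorem, any $x\in K_j$ has a non-zero multiple that comes from $\pi_{j+1}(Z,V)$. If $2j<m$, we can do surgery on this class, keeping the normal structure \cite[Theorem 1.1]{Wa}. If $x\neq0$, this replaces $K_j$ by $K_j/\Q x$ and does not change the lower groups. This is clear for $2j+1<m$. For $2j+1=m$, the class $x$ has non-zero intersection with a class in $K_{j+1}$, so the meridian of the sphere is rationally null-homologous in its complement, and the same conclusion holds. Thus we can arrange that $K_j=0$ for $j<m/2$. By duality, $K_j=0$ for all $0<j<m$ except possibly $j=m/2$.

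\smallskip
\emph{Step 3: making $\Sigma_0$ a rational homology sphere.} If $d$ is odd, this is achieved by Step 2. Suppose that $d=2r$ and $K_r\neq0$. There is a non-zero $x\in K_r$ with $x\cdot x=0$. For $r$ odd any non-zero class will do. For $r$ even, the rational Pontryagin classes of $\Sigma_0$ vanish, so its integral intersection form is unimodular of signature zero, and such a form represents zero \cite[Chapter V]{Se}.

A multiple of $x$ comes from $\pi_{r+1}(F,\Sigma_0)$ and determines a regular homotopy class of framed immersions. The self-intersection invariant of twice this class vanishes, since $x\cdot x=0$. As $r\geq3$, the doubled class contains an embedding \cite[Theorem 5.2]{Wa}. The class $x$ has a rational dual, so surgery on this embedding lowers $\dim K_r$ by two and preserves the vanishing in lower degrees. After finitely many such surgeries, $\Sigma_0$ is a simply connected rational homology sphere.

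\smallskip
\emph{Step 4: the cobordism.} Now $M_0\#\Sigma_0\to E$ is a rational equivalence. Apply Step 2 to an $E$-bordism $V$ from $M_0\#\Sigma_0$ to $M_1$. If $d+1$ is odd, take $W=V$ and $\Sigma=\Sigma_0$.

Suppose that $d+1=2r$, so that $r\geq4$. Represent a basis of $K_r$ by immersed spheres in general position, and take a regular neighborhood of their union. Add thickened arcs and $2$-disks that make it connected and kill its free fundamental group. We obtain a simply connected $U\subset\operatorname{Int}V$ whose only reduced rational homology is $H_r(U;\Q)=K_r$. Its boundary and its complement are simply connected, since $U$ is built from handles of index at most $r\leq 2r-3$. The intersection form on $K_r$ is non-degenerate, so $\partial U$ is a rational homology sphere.

Join $U$ to the end $M_0\#\Sigma_0$ by a thickened arc, and let $W$ be the complement of $U$ and this arc. It is a cobordism from $M_0\#\Sigma$ to $M_1$, where $\Sigma=\Sigma_0\#\partial U$ with a suitable orientation on $\partial U$. By duality, $H_*(V,W;\Q)$ is the dual of $K_r$, placed in degree $r$. The map $H_*(V,M_1;\Q)\to H_*(V,W;\Q)$ is the adjoint of the intersection form, and so is an isomorphism. Hence $H_*(W,M_1;\Q)=0$, and by duality the same holds for the other end.

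If $H=Spin$, then all of the manifolds constructed are spin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Sigma$ and $W$ from Proposition \ref{prop:surgery}. Their homology is finitely generated, so for some $k$ they are a $\Zk$-homology sphere and a $\Zk$-homology cobordism. Remove from $W$ a tubular neighborhood of an arc joining its two ends. Theorem \ref{thm:cob} then shows that $\M((M_0\#\Sigma)')$ and $\M(M_1')$ are $k$-isogenous.

The manifold $(M_0\#\Sigma)'$ is the boundary connected sum of $M_0'$ and the $k$-ball $\Sigma'$, and it has the parity of $M_0$. So $\M(M_0')\to\M((M_0\#\Sigma)')$ is a $k$-isogeny, by Theorem \ref{thm:ball}. This proves the first assertion. Enlarge $k$ so that the fundamental groups of the fibres of the resulting isogenies are $k$-groups. Statements (i)--(iii) then follow from Lemma \ref{lem:isogeny}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
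For $M=M_0$ or $M_1$ there is a fibre sequence
\[
\Diff^\partial(M')\longrightarrow\Diff(M)\longrightarrow\Fr(M).
\]
The second map is evaluation for an action on $\Fr(M)$. For $i\geq2$, its image on $\pi_i$ therefore lies in the $i$-th Gottlieb group of the universal cover of a component of $\Fr(M)$. This cover is a simply connected finite complex, so only finitely many of its Gottlieb groups are rationally non-zero \cite{FH}. For large $i$ we obtain a short exact sequence
\[
0\to\pi_{i+1}(M)\otimes\Q\to\pi_i\Diff^\partial(M')\otimes\Q\to\pi_i\Diff(M)\otimes\Q\to0,
\]
where we have used that $\pi_i(O(d))$ is finite for large $i$. The first term is finite dimensional. The first two terms have the same dimensions for $M_0$ and $M_1$, and hence so does the third.
\end{proof}

\section{The Stabilization Map}\label{sec:stab}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Identify $M\#\Sigma$ with the boundary connected sum of $M$ and $\Sigma'$. Since $\Sigma'$ is $2$-connected, (H1) shows that $M\subset M\#\Sigma$ is admissible. By Proposition \ref{prop:adm}(i), the fibre of $s$ is $k$-finite. Lemma \ref{lem:isogeny} gives the statement about homotopy groups. It also gives surjectivity on rational homology, since a finite covering map has this property.

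Let $M=D^d$. The group $\pi_0\Diff^\partial(D^d)$ is finite \cite{Ce, KM}, and hence so is $\pi_0\Diff^\partial(\Sigma')$. The rational homology of each classifying space is thus the space of coinvariants in the rational homology of its universal cover. These universal covers are rationally equivalent, so it suffices to show that both actions are trivial.

Boundary connected sum gives a map $\M(D^d)\times\M(\Sigma')\to\M(\Sigma')$. It restricts to $s$ on the first factor and to an equivalence on the second. Passing to universal covers, we see that $\pi_1\M(\Sigma')$ acts trivially on the image of the homology of the universal cover of $\M(D^d)$. Rationally this image is everything. The case $\Sigma=S^d$ gives the triviality of the other action.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
The isomorphism is Theorem \ref{thm:stab} with $\Sigma=W_k^{\# g}$. Under it, each Miller--Morita--Mumford class of positive degree restricts to the corresponding class of the universal sphere bundle over $\BDiff^\partial(D^{4n+1})$. By the Alexander trick this bundle is topologically trivial. Rational Pontryagin classes are topological invariants, and the rational Euler class is zero in odd dimensions. So these classes vanish.
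\end{proof}

\end{document}
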